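\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ein}{E^{\rm in}_n}
\newcommand{\Eout}{E^{\rm out}_n}
\DeclareMathOperator{\diam}{diam}

\title{The Fluctuations of Internal Diffusion Limited Aggregation\\ on Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Internal Diffusion Limited Aggregation (IDLA) on the supercritical percolation cluster of $\Z^d$ is known to grow like a Euclidean ball, with an error $o(n)$ at radius $n$. We determine the order of this error. For every $d\ge2$ and $p_c<p<1$, it is almost surely $(\log n)^{(2d-1)/(2d-2)}$, up to constant factors. In particular, the logarithmic bounds that hold on $\Z^d$ fail on the cluster. When $d\ge3$, the aggregate is nevertheless contained in the ball of radius $n+O(\log n)$.

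The main tool is a homogenization estimate that holds down to scale $\log n$. It is proved by testing harmonic functions of an exceptional environment against the corrector of a typical environment coupled to it.
\end{abstract}

\section{Introduction}

Internal Diffusion Limited Aggregation (IDLA) grows a random set by releasing random walks from the origin one at a time, each walk occupying the first vacant vertex that it finds \cite{DF}. On $\Z^d$, Lawler, Bramson and Griffeath \cite{LBG} showed that the aggregate is asymptotically a ball. Lawler \cite{Law} bounded the error at radius $n$ by $n^{1/3+o(1)}$. The bounds $O(\log n)$ for $d=2$ and $O(\sqrt{\log n})$ for $d\ge3$ come from the work of Asselah and Gaudilli\`ere \cite{AG1,AG2} and of Jerison, Levine and Sheffield \cite{JLS1,JLS2}.

Much less is known on the infinite cluster of supercritical percolation. Shellef \cite{She} proved that the aggregate fills a ball, and Duminil-Copin, Lucas, Yadin and Yehudayoff \cite{DLYY} proved the matching outer bound. Together these results say that the error is $o(n)$. We know of no earlier rate. Our main theorem gives the exact order.

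\begin{thm}\label{main}
Fix $d\ge2$ and $p_c(\Z^d)<p<1$. Let $\C$ be the infinite cluster of bond percolation on $\Z^d$, conditioned to contain the origin $o$. Let $b(n)$ be the number of $x\in\C$ with $|x|<n$, and let $A_{b(n)}$ be the IDLA aggregate of $b(n)$ particles on $\C$. Define
\[
\Ein=n-\min\{|x|:x\in\C\setminus A_{b(n)}\},\qquad \Eout=\max\{|x|:x\in A_{b(n)}\}-n .
\]
There are constants $c,C>0$, depending only on $d$ and $p$, such that almost surely, for all large $n$,
\[
c\,(\log n)^{\frac{2d-1}{2d-2}}\le\max(\Ein,\Eout)\le C\,(\log n)^{\frac{2d-1}{2d-2}} .
\]
If $d\ge3$, then in addition $\Eout\le C\log n$, and so $\Ein$ has order $(\log n)^{\frac{2d-1}{2d-2}}$.
\end{thm}

The exponent comes from traps. Near the sphere of radius $n$, the cluster contains chambers of volume about $(\log n)^{d/(d-1)}$ that can be entered only through a corridor of length about $\log n$. A vertex at depth $h$ below the surface of the aggregate has been visited about $h^2$ times, and a visit to the mouth of a corridor leads into the chamber with probability about $1/\log n$. The chamber therefore fills only when $h^2$ reaches $(\log n)^{1+d/(d-1)}$. Most of the paper is devoted to showing that nothing worse happens. We do not determine the order of $\Eout$ by itself: we prove no lower bound for it, and for $d=2$ our upper bound is $C(\log n)^{3/2}$.

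As on $\Z^d$, the upper bound rests on a mean value property for harmonic functions. Quantitative homogenization on $\C$ was developed by Armstrong and Dario \cite{AD}, Dario \cite{Dar} and Gu \cite{Gu}. Their estimates have stretched exponential tails with an unspecified exponent, so a union bound loses an unspecified power of $\log n$. We remove this loss with Marton's coupling \cite{Mar}. The probabilistic part of the proof adapts the particle counting of \cite{LBG,AG1,AG2}, the thin tentacle estimates of \cite{JLS1,AG2}, and the absorption scheme of \cite{DLYY}.

\subsection{Definition of IDLA and notation}

Let $\omega$ be the percolation configuration and $\bP$ its unconditioned law. Put $A_0=\emptyset$. Particle $j$ performs a simple random walk $\xi_j$ on $\C$ from $o$. It \emph{settles} at the first time $t_j$ at which it is outside $A_{j-1}$, and $A_j=A_{j-1}\cup\{\xi_j(t_j)\}$. The particle \emph{visits} a set if it lies in that set at some time up to $t_j$. We write $\PP$ for the law of the walks given $\omega$, and $\PP_x$ for a single walk from $x$.

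Let $B_x(r)=\{y\in\C:|y-x|<r\}$ for $x\in\R^d$. Let $\Lambda_x(r)=\{y\in\Z^d:|y-x|_\infty\le r\}$ and $\Lambda(r)=\Lambda_o(r)$. Diameters are taken in the norm $|\cdot|_\infty$. A set of vertices is \emph{connected} if it is connected by open edges. Put
\[
Lu(x)=\sum_{y\sim x}\omega_{xy}\big(u(y)-u(x)\big),\qquad \cE(u,v)=\sum_e\omega_e\nabla u(e)\nabla v(e),\qquad \cE(u)=\cE(u,u).
\]
Harmonic, subharmonic and superharmonic refer to $L$, while $\Delta$ is the Laplacian of $\R^d$. For finite $\D\subset\C$, the Green function $g_\D(\cdot,z)$ vanishes off $\D$ and solves $-Lg=\one_{\{z\}}$ in $\D$. If $\eta$ is finitely supported, and $u$ is either harmonic or nonnegative and subharmonic on its support, summation by parts gives the Caccioppoli inequality
\begin{equation}\label{cacc}
\cE(\eta u)\le\sum_{\{x,y\}}\omega_{xy}\,u(x)u(y)\big(\eta(x)-\eta(y)\big)^2 .
\end{equation}

Constants depend only on $d$ and $p$, and we ignore integer parts. Throughout, $n$ is large and
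\[
\ell=\log n,\qquad h=\ell^{\frac{2d-1}{2d-2}},\qquad H=\begin{cases}\ell^{3/2}=h&\text{if }d=2,\\ K_1\ell&\text{if }d\ge3,\end{cases}
\]
where $K_1$ is a large constant. A probability is \emph{negligible} if it is at most $Cn^{-10d}$.

\subsection{Known estimates}

We use the following results. Theorem numbers for \cite{AD,Dar,Gu} refer to the arXiv versions.

\medbreak\noindent\textbf{Good boxes (G).} An open path is \emph{$m$-long} if its diameter is at least $m$. A vertex $x$ is \emph{$m$-good} if every box $\Lambda_y(m)\subset\Lambda_x(10m)$ contains an $m$-long path, and any two $m$-long paths in $\Lambda_x(10m)$ are joined by an open path in $\Lambda_x(10m)$. By \cite{PP,AP}, this fails with probability at most $Ce^{-cm}$.

Let $\rho=\rho(x)$ be the least $m$ such that $x$ is $k$-good for all $k\ge m$. It has an exponential tail. By induction on $k$, every $\rho$-long path in $\Lambda_x(10\rho)$ lies in $\C$. Hence $\C$ meets $\Lambda_y(\rho)$ for each $y\in\Lambda_x(9\rho)$, and finite clusters that meet $\Lambda_x(9\rho)$ have diameter less than $\rho$.

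\medbreak\noindent\textbf{Chemical distance (D).} By \cite{AP}, with probability at least $1-Ce^{-cr}$, any two vertices of $\C\cap\Lambda_x(r)$ are within graph distance $Cr$.

\medbreak\noindent\textbf{Regularity (R).} By \cite[Theorem 2(iii)]{AD} with $k=0$, there are $s_0>0$ and variables $\X(x)$ with $\bP[\X(x)>t]\le C\exp(-ct^{s_0})$ such that the following holds. If $\X(x)\le r\le R$ and $u$ is harmonic on $\C\cap\Lambda_x(R)$, then for some $a\in\R$,
\[
r^{-d}\sum_{\C\cap\Lambda_x(r)}(u-a)^2\le C\Big(\frac rR\Big)^2R^{-d}\sum_{\C\cap\Lambda_x(R)}u^2 .
\]

\medbreak\noindent\textbf{Corrector and flux (CF).} There are harmonic functions $\phi_i(x)=x_i+\chi_i(x)$ on $\C$, $1\le i\le d$, with stationary gradients. Put $\lambda(r)=\log^{1/2}(2+r)$ if $d=2$ and $\lambda(r)=1$ if $d\ge3$. By \cite[Theorem 1]{Dar}, for every $q\ge1$,
\[
\bE\big[|\chi(x)-\chi(y)|^q\,\one_{x,y\in\C}\big]\le C_q\,\lambda(|x-y|)^q .
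\]
Let $J_{ij}(x)=\phi_i(x+e_j)-\phi_i(x)$ if $\{x,x+e_j\}$ is an open edge of $\C$, and $J_{ij}(x)=0$ otherwise. By \cite[Proposition 1.1]{Gu}, there is a constant $\bar a>0$ such that each field $Z=J_{ij}-\bar a\one_{i=j}$ satisfies
\begin{equation}\label{clt}
\bE\Big[\Big(s^{-d}\sum_{\Lambda(s)}Z\Big)^2\Big]\le Cs^{-d}\qquad\text{for all integers }s\ge1 .
\end{equation}

\medbreak\noindent\textbf{Limit shape (S).} By \cite{She} and \cite[Theorem 1]{DLYY}, $\max(\Ein,\Eout)=o(n)$ almost surely.

\subsection{Main estimate}

The next theorem says that harmonic functions on $\C$ are almost harmonic in the sense of distributions, uniformly over all boxes of side at least $\log n$.

\begin{thm}\label{weak}
There are constants $K_0,C$ such that, almost surely, the following holds for all large $n$. Put
\[
\beta(r)=H\ell^{-1/4}\quad\text{if }r\le\ell^{K_0},\qquad \beta(r)=CH/\ell\quad\text{if }r>\ell^{K_0}.
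\]
Let $x\in\Lambda(n)$ and $\ell\le r\le n$. Let $f$ be harmonic on $\C\cap\Lambda_x(4r)$. Let $\varphi$ be smooth and supported in $x+[-r,r]^d$, with $|\nabla^j\varphi|\le r^{2-j}$ for $0\le j\le3$. Then
\[
\Big|\sum_{\C}f\,\Delta\varphi\Big|\le\beta(r)\,r^{d-1}\max_{\C\cap\Lambda_x(4r)}|f| .
\]
\end{thm}

We only need two properties of $\beta$. When $s$ runs over a geometric sequence of ratio $2$ in $[\ell,n]$,
\begin{equation}\label{sumbeta}
\sum_s\beta(s)\le CH,\qquad \sum_{s\ge cH}\beta(s)/s=o(1).
\end{equation}

Section~\ref{s:walk} contains estimates for random walk at scale $\log n$. Sections~\ref{s:upper} and~\ref{s:lower} prove Theorem~\ref{main}, assuming Theorem~\ref{weak}, which is proved in Section~\ref{s:weak}.

\section{Random walk on the cluster at logarithmic scales}\label{s:walk}

We start with an isoperimetric inequality, proved by a block argument of the kind used in \cite{Bar,BBHK}; see also \cite{Pete}. Partition $\Z^d$ into \emph{tiles}, which are translates of $\Lambda(m_0)$. A tile with centre $x$ is \emph{good} if every vertex of $\Lambda_x(10m_0)$ is $m_0$-good. A set of tiles is \emph{faulty} if it is $*$-connected (diagonal steps are allowed) and fewer than half of its tiles are good. Goodness has a bounded range of dependence, measured in tiles. So by (G) and a Peierls bound, we can fix $m_0$ such that a given tile lies in a faulty set of $k$ or more tiles with probability at most $e^{-k}$. Put
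\[
\sigma(S)=\max\big(\diam S,\ |S|^{(d-1)/d}\big).
\]

\begin{lemma}\label{iso}
There is $c_0>0$ with the following property. Let $\Lambda$ be a cube that is a union of tiles. Let $S\subset\Lambda$ be connected and miss a subcube whose side is at least $1/(100d)$ times that of $\Lambda$. If $\sigma(S)\ge1/c_0$ and $\Lambda$ contains no faulty set of $c_0\sigma(S)$ or more tiles, then at least $c\,\sigma(S)$ open edges join $S$ to $\Lambda\setminus S$.
\end{lemma}

\begin{proof}
Let $\hat S$ be the set of tiles that meet $S$. Among the other tiles of $\Lambda$, let $F$ be the component containing the tiles inside the subcube. The set $I$ of tiles of $F$ adjacent to $\hat S$ is $*$-connected \cite{DP,Tim}. Since $F$ contains a fixed fraction of all the tiles, the isoperimetric inequality in a cube gives $|I|\ge c|S|^{(d-1)/d}$.

We also have $|I|\ge c\diam S$. Indeed, $I$ lies in a cube of tiles of side $|I|$. If that cube is much smaller than $\Lambda$, the tiles outside it form a connected set that meets $F$ and avoids $I$. They then all belong to $F$, so $\hat S$ lies in the small cube.

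Thus $|I|\ge c_0\sigma(S)$, and at least half of the tiles of $I$ are good. For such a tile $Q$, choose a box $\Lambda_y(10m_0)\subset\Lambda$ containing all vertices of $\Lambda$ within distance $3m_0+1$ of $Q$. This box contains an $m_0$-long path in $S$, and another one in $Q$, which is disjoint from $S$. An open path in the box joins the two, and one of its edges leaves $S$. Each edge is found in this way for boundedly many tiles.
\end{proof}

Call $x$ \emph{sound at scale $r$} if $\Lambda_x(4r)$ contains no faulty set of $c_0r/(3d)$ or more tiles. For $r\ge C$, this depends only on the edges in $\Lambda_x(5r)$ and fails with probability at most $Ce^{-cr}$. The next lemma is De Giorgi's iteration \cite{DG}. We apply it only to the components of level sets that contain $x$. These have large diameter, so traps do not interfere.

\begin{lemma}\label{growth}
There is $\eps_0>0$ with the following property. Let $x\in\C$ be sound at scale $r\ge C$, and let $v\le1$ be subharmonic on $B_x(r)$. If the component of $x$ in $\{v>0\}\cap B_x(r)$ has at most $\eps_0r^d$ vertices, then $v(x)\le1/2$.
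\end{lemma}

\begin{proof}
Suppose $v(x)>1/2$. For $k\le\log_2r-4$, put $a_k=(1-2^{-k})/2$ and $r_k=(1+2^{-k})r/2$. Let $S_k$ be the component of $x$ in $\{v>a_k\}\cap B_x(r_k)$. By the maximum principle, $\diam S_k\ge r/(3d)$.

Take a cutoff $\eta$ equal to $1$ on $B_x(r_{k+1})$ and to $0$ off $B_x(r_k-1)$, with gradient at most $C2^k/r$. Let $u=\eta\,(v-a_k)\one_{S_k}$. By \eqref{cacc}, $\cE(u)\le C4^kr^{-2}|S_k|$. For $0\le s<a_{k+1}-a_k$, the component of $x$ in $\{u>s\}$ contains $S_{k+1}$. Lemma~\ref{iso}, the coarea formula and Cauchy--Schwarz give
\[
2^{-k}|S_{k+1}|^{(d-1)/d}\le C\sum_e\omega_e|\nabla u(e)|\le C|S_k|^{1/2}\cE(u)^{1/2}\le C2^k|S_k|/r .
\]
So $m_k=|S_k|/r^d$ satisfies $m_{k+1}\le(C4^km_k)^{d/(d-1)}$. If $\eps_0$ is small, induction gives $m_k\le\eps_04^{-dk}$. For the last value of $k$ this forces $|S_k|<1$, a contradiction.
\end{proof}

We will also use Lemma~\ref{growth} below scale $\ell$. This is possible on most spheres. Given $z$ and $r$, call an integer $j\in[1,r]$ \emph{clear} if every $x$ with $j-1\le|x-z|<j+1$ is sound at all integer scales in $[\sqrt r,r]$.

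\begin{lemma}\label{clear}
For $r\ge\ell$, except with negligible probability, at most $C\ell$ integers in $[1,r]$ are not clear.
\end{lemma}

\begin{proof}
Each integer that is not clear provides a pair $(x,s)$ such that $x\in\Lambda_z(2r)$ is not sound at scale $s\ge\sqrt r$. By Vitali's lemma, we can select pairs $(x_i,s_i)$ whose boxes $\Lambda_{x_i}(5s_i)$ are disjoint and whose tripled boxes cover all these $x$. The number of integers that are not clear is at most $C\sum s_i$. By independence, the probability that such a disjoint family exists with $\sum s_i\ge t$ is at most $e^{-ct/2}\prod_{x,s}(1+Ce^{-cs/2})\le2e^{-ct/2}$.
\end{proof}

By Borel--Cantelli, almost surely for large $n$, the following hold for all vertices in $\Lambda(n^2)$ and radii up to $n^2$: $\rho(x)\le C\ell$; faulty sets have fewer than $C\ell$ tiles; (D) holds for $r\ge C\ell$; and the conclusion of Lemma~\ref{clear} holds. \emph{Until Section~\ref{s:weak} we assume these properties and the conclusion of Theorem~\ref{weak}.} All vertices and radii will be $O(n)$. In particular, Lemma~\ref{iso} applies whenever $\sigma(S)\ge C_0\ell$, for a constant $C_0$.

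The next three lemmas hold for $r\ge r_0$, where $r_0$ is a large constant times $\ell$.

\begin{lemma}\label{locmax}
If $z\in\C$ and $v\ge0$ is subharmonic on $B_z(r)$, then $v(z)\le Cr^{-d}\sum_{B_z(r)}v$.
\end{lemma}

\begin{proof}
Suppose that the sum equals $r^d$ and that $v(z)\ge M$, a large constant. We construct clear integers $j_0<j_1<\cdots$ such that $M_k=\max_{B_z(j_k+1)}v\ge(3/2)^kM$. Let $j_0$ be the first clear integer.

Given $j_k$, the maximum principle provides $x$ with $v(x)=M_k$ and $j_k\le|x-z|<j_k+1$. Put $w_k=\max(\sqrt r,(2r^d/(\eps_0M_k))^{1/d})$. At most $\eps_0w_k^d$ vertices of $B_z(r)$ have $v>M_k/2$. Lemma~\ref{growth}, applied to a multiple of $v-M_k/2$, gives $\max_{B_x(w_k)}v\ge3M_k/2$. Let $j_{k+1}$ be the first clear integer that is at least $j_k+w_k$.

For $k\le10d\log r$, we have $j_k+w_k\le CrM^{-1/d}+C\sqrt r\log r+C\ell<r/2$. The construction can thus be continued up to $k=10d\log r$, which contradicts $M_k\le r^d$.
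\end{proof}

Taking $v=1$ and using $\rho\le C\ell$, we get $|B_x(r)|\ge cr^d$, also for centres $x\in\R^d$. Next we show that the walk can be steered.

\begin{lemma}\label{tube}
Let $\Gamma\subset\R^d$ be a curve of length at most $Kr$ from $x\in\C$ to a point $y$. With probability at least $c(K)>0$, the walk from $x$ hits $B_y(r)$ before its distance from $\Gamma$ exceeds $r$.
\end{lemma}

\begin{proof}
By chaining small balls along $\Gamma$, it suffices to prove the following for $r\ge C\ell$. If $|x-y|\le r$, and $f$ is the probability of hitting $B_y(r/10)$ before leaving $B_x(10dr)$, then $f(x)\ge c$.

Take a cube of tiles $\Lambda$ with $\Lambda_x(2r)\subset\Lambda\subset\Lambda_x(3r)$. The functions $f_j=(1-2^jf)_+$ are subharmonic on $B_x(10dr)$, so by \eqref{cacc} their energy on $\C\cap\Lambda$ is at most $Cr^{d-2}$. Since $f\ge0$ is superharmonic, its values at the two ends of an open edge differ by a factor of at most $2d$. Each edge therefore carries a nonzero gradient of $f_j\wedge\frac12$ for only boundedly many $j$. Given $J$, some $j\le J$ has at most $Cr^d/J$ such edges in $\Lambda$. By Cauchy--Schwarz and the coarea formula, for some $s\in(0,\frac12)$ the set $\{f_j>s\}$ has at most $Cr^{d-1}/\sqrt J$ open boundary edges inside $\Lambda$.

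Suppose $f(x)<2^{-J-2}$, so that $f_j(x)>3/4$. The component $S$ of $x$ in $\{f_j>s\}\cap\Lambda$ misses $B_y(r/10)$, and has diameter at least $r$ by the maximum principle. If $J$ is a large constant, Lemma~\ref{iso} gives $|S|\le\eps_0r^d$. This contradicts Lemma~\ref{growth} for $v=(f_j-s)/(1-s)$.
\end{proof}

We now measure the effect of traps. Put $V=(C_0\ell)^{d/(d-1)}$. For $z\in\C$, let $\kappa(z)$ be the least $k$ such that more than $V$ vertices lie within graph distance $k$ of $z$. By the volume bound and (D),
\begin{equation}\label{kappa}
c\ell^{1/(d-1)}\le\kappa(z)\le C\ell,\qquad\text{and so}\qquad V\kappa(z)\le Ch^2 .
\end{equation}
The proof of the next lemma is the classical level set argument; compare \cite{DR}.

\begin{lemma}\label{green}
For $z\in\C$, the function $g=g_{B_z(r)}(\cdot,z)$ satisfies
\[
\max g\le C\kappa(z),\qquad cr^2\le\sum g\le C\big(r^2+V\kappa(z)\big),\qquad g(y)\le Cr^{2-d}\ \text{ if }|y-z|\ge r/100 .
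\]
\end{lemma}

\begin{proof}
For $0\le t<g(z)$, the set $S_t=\{g>t\}$ is connected and contains $z$. Call $t$ \emph{regular} if $\sigma(S_t)\ge C_0\ell$. Let $s<t$ be regular, with $|S_s|\le2|S_t|$, and put $u=(g\wedge t-s)_+$. Then $\cE(u)\le\cE(g,u)=t-s$. By Lemma~\ref{iso},
\[
c(t-s)|S_t|^{(d-1)/d}\le\sum_e\omega_e|\nabla u(e)|\le C|S_t|^{1/2}(t-s)^{1/2}.
\]
So the regular levels with $2^j\le|S_t|<2^{j+1}$ form an interval of length at most $C2^{j(2/d-1)}$.

The other levels have $|S_t|\le V$. The unit current $\nabla g$ is at most $1$ on every open edge, so these levels are at least $g(z)-\kappa(z)$. Summing the lengths of all the intervals bounds $\max g=g(z)$; for $d=2$ we use $\log r\le C\kappa(z)$. The identity $\sum g=\int|S_t|\,dt$ gives the upper bound on $\sum g$. If $|y-z|\ge r/200$, all levels below $g(y)$ are regular. The sum of $g$ over such $y$ is thus at most $Cr^2$, and Lemma~\ref{locmax} gives the pointwise bound.

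Finally, let $M=\max_{|y-z|\ge r/4}g(y)$. Take a linear cutoff $\eta$ equal to $1$ on $B_z(r/3)$ and to $0$ off $B_z(r)$. Then $1=\cE(g\wedge M,\eta)\le C(Mr^{d-2})^{1/2}$. Hence $M\ge cr^{2-d}$, and $\sum g\ge cr^2$ by Lemma~\ref{locmax}.
\end{proof}

\section{An upper bound on the fluctuations}\label{s:upper}

In this section, Lemmas~\ref{locmax}--\ref{green} are applied only at radii that are at least a dimensional constant times $H$. We fix $K_1$ so that these radii exceed $r_0$.

\subsection{The mean value property}

Fix $n/2\le R\le n$ and let $\delta(y)=R-|y|$. For $H\le t\le R/2$, a \emph{$t$-bump} is a smooth radial function $\psi:\R^d\to[0,1]$, supported in $\{t\le\delta\le8t\}$, with $|\nabla^j\psi|\le Ct^{-j}$ for $j\le3$. Fix $t$-bumps $\psi_t$, $t=H,2H,4H,\dots$, whose sum is at most $1$ and equals $1$ on $\{\delta\ge2H\}$.

\begin{lemma}\label{mean}
There is $\theta_R\in[c,C]$ with the following property. Let $f\ge0$ be harmonic on $B_o(R)$, and suppose that $\sum_{0<\delta\le t}f\le Mt$ for all $t\ge H$. Then, for every $t$-bump $\psi$,
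\[
\Big|\sum_\C f\psi-\theta_Rf(o)\int\psi\Big|\le o(1)\,Mt,\qquad\text{and}\qquad\Big|\sum_{B_o(R)}\big(f-f(o)\big)\Big|\le CMH .
\]
The term $o(1)$ tends to $0$ as $n\to\infty$, uniformly in all the data.
\end{lemma}

\begin{proof}
Let $\mu$ be a smooth radial probability density supported in the unit ball and positive at $0$. Put $\mu_s=s^{-d}\mu(\cdot/s)$, $R_1=R/(100d)$ and $\theta_R=\sum_\C\mu_{R_1}$.

We first compare $f(o)$ with an average. Lemma~\ref{locmax} gives $f\le CMR^{1-d}$ on $B_o(R/2)$. We have $\X(o)\le H$ for large $n$. So (R) and Lemma~\ref{locmax} give $|f-f(o)|\le CsMR^{-d}$ on $\C\cap\Lambda(4s)$, for $H\le s\le R_1$. By Newton's theorem, $\mu_s-\mu_{s/2}=\Delta\varphi$ with $\varphi$ supported in the ball of radius $s$ and $|\nabla^j\varphi|\le Cs^{2-d-j}$. Theorem~\ref{weak} gives
\[
\Big|\sum_\C\big(f-f(o)\big)(\mu_s-\mu_{s/2})\Big|\le C\beta(s)MR^{-d}.
\]
Sum this over $s=R_1,R_1/2,\dots$ down to scale $H$, and use the pointwise bound at the last scale. By \eqref{sumbeta},
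\begin{equation}\label{centre}
\Big|\sum_\C f\mu_{R_1}-\theta_Rf(o)\Big|\le CHMR^{-d}.
\end{equation}

Now let $\psi$ be a $t$-bump, so that $\int\psi\le CtR^{d-1}$. The equation $\Delta\varphi=\psi-(\int\psi)\mu_{R_1}$ has a radial solution that vanishes on $\{\delta\le t\}$. Integrating the radial equation gives $|\nabla^j\varphi|\le Ct\delta^{1-j}$ for $0\le j\le3$. Split $\varphi$ by a Whitney partition of unity, subordinate to boxes $\Lambda_x(s)$ with $s$ a power of $2$ comparable to $\delta(x)$. Choose the boxes small enough that the boxes $\Lambda_x(8s)$ lie in $\{\delta\ge\delta(x)/2\}$ and have bounded overlap. By Theorem~\ref{weak} and Lemma~\ref{locmax}, one piece contributes at most $C(t/s)\beta(s)s^{-1}\sum_{\C\cap\Lambda_x(8s)}f$ to $|\sum_\C f\Delta\varphi|$. All the pieces of size $s$ together contribute at most $CMt\beta(s)/s$. With \eqref{centre}, we obtain
\[
\Big|\sum_\C f\psi-\theta_Rf(o)\int\psi\Big|\le CMt\Big(\frac HR+\sum_{s\ge ct}\frac{\beta(s)}s\Big).
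\]
The first claim follows from \eqref{sumbeta}.

Summing the last display over the bumps $\psi_t$ shows that $\Psi=\sum_t\psi_t$ satisfies $|\sum f\Psi-\theta_Rf(o)\int\Psi|\le CMH$. The same bound holds for the constant function $f(o)\le CMR^{1-d}$. Subtracting, $|\sum(f-f(o))\Psi|\le CMH$. The remaining layer $\{0<\delta\le2H\}$ contributes at most $CMH$.
\end{proof}

We apply this to a Green function whose pole is close to the boundary.

\begin{lemma}\label{ball}
Let $H\le D\le n/100$ and $\D=B_o(R+2D)$. Let $z\in\D$ satisfy $|z|\ge R+D$, and put $g=g_\D(\cdot,z)$. Then
\begin{enumerate}
\item[(a)] $\sum_{0<\delta\le t}g\le CDt$ for all $t\ge H$, and $\big|\sum_{B_o(R)}(g-g(o))\big|\le CDH$;
\item[(b)] $\sum_{B_o(R)}g^2\le CD^{4-d}\ell$ and $\sum_{\D\setminus B_o(R)}g\le C(D^2+V\kappa(z))$;
\item[(c)] $g(o)\ge cDR^{1-d}$ if $|z|=R+D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=\{y\in\D:\delta(y)\le10D\}$. For $y\in Y$, let $G$ be the maximum of $g_\D(x,y)$ over $|x-y|\ge D/5$. It is attained at some $x$ with $|x-y|<D/5+1$. By Lemma~\ref{tube}, the walk from any vertex of $B_y(D/4)$ leaves $\D$ before leaving $B_y(20D)$ with probability at least $c$. Hence $G\le g_{B_y(20D)}(x,y)+(1-c)G$, and $G\le CD^{2-d}$ by Lemma~\ref{green}.

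If also $|y-z|\ge D/4$, it follows that
\[
g(y)\le CD^{2-d}\,\PP_z[\text{hit }B_y(D/4)\text{ before leaving }\D]\le CD^{2-d}\,\PP_z[\text{leave $\D$ at a vertex of }B_y(20D)].
\]
Summing over $y$,
\begin{equation}\label{layer}
\sum_{Y\setminus B_z(D/4)}g\le CD^2 .
\end{equation}
On $B_z(D/4)$ we have $g\le g_{B_z(20D)}(\cdot,z)+CD^{2-d}$. With Lemma~\ref{green}, this proves the second part of (b).

Lemma~\ref{locmax} at radius $D/2$ and \eqref{layer} give $\sum_{0<\delta\le t}g\le CDt$ for $H\le t\le9D$. Let $M=\sup_{t\ge H}t^{-1}\sum_{0<\delta\le t}g$, which is finite. Take a $D$-bump $\psi$ equal to $1$ on $\{2D\le\delta\le4D\}$. Lemma~\ref{mean} applied to $\psi$ gives $R^{d-1}g(o)\le CD+o(1)M$. Applied to the bumps $\psi_t$, it then gives $M\le CD+o(1)M$. So $M\le CD$, and (a) follows from Lemma~\ref{mean}.

For $t\ge D$, (a) and Lemma~\ref{locmax} give $g\le CDt^{1-d}$ on $\{t\le\delta\le2t\}$. This shell contributes at most $CD^2t^{2-d}$ to $\sum g^2$. The layer $\{0<\delta\le D\}$ contributes at most $CD^{4-d}$. Summing over dyadic $t$ completes (b).

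Let $|z|=R+D$. By Lemma~\ref{tube}, with probability at least $c$ the walk from $z$ reaches a vertex $x$ with $|\delta(x)-3D|\le D/4$ before leaving $\D$. Lemma~\ref{green} in $B_x(D/2)$ then gives $\sum g\psi\ge cD^2$. Since $M\le CD$, Lemma~\ref{mean} yields (c).
\end{proof}

\subsection{The inner bound}

Write $N=b(n)$ and $A=A_N$. The following inequality is an exponential form of the counting argument of \cite{LBG,AG1}. Let $T\subset\D\subset\C$ be finite, and let $f(y)$ be the probability that the walk from $y$ hits $T$ before leaving $\D$. Let $W$ be the number of particles that visit $T$ before leaving $\D$. Let $A'\subset A$ be the set of vertices occupied by the particles that visit neither $T$ nor $\C\setminus\D$.

\begin{lemma}\label{count}
For every $s>-1$, $\ \EE\big[(1+s)^W\prod_{y\in A'}(1+sf(y))\big]\le e^{sNf(o)}$.
\end{lemma}

\begin{proof}
Continue all the walks after they settle, and let $W^*$ be the number that hit $T$ before leaving $\D$. Then $\EE(1+s)^{W^*}=(1+sf(o))^N$. Given the walks up to their settling times, $W^*-W$ is a sum of independent Bernoulli variables with parameters $f(y)$, $y\in A'$.
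\end{proof}

Put $D_z=\max\big(H,\sqrt{V\kappa(z)}\big)$. By \eqref{kappa}, $D_z\le Ch$, so the next lemma shows that $\Ein\le Ch$.

\begin{lemma}\label{inner}
There is $C_1$ such that, almost surely for large $n$, every $z\in\C$ with $|z|\le n-C_1D_z$ belongs to $A$.
\end{lemma}

\begin{proof}
By (S), we may assume $|z|\ge2n/3$. Apply Lemma~\ref{ball} with $D=D_z$ and $R=|z|-D$. The volume bound gives $N-b(R)\ge cC_1Dn^{d-1}$. Hence, for $C_1$ large,
\[
Ng(o)-\sum_\D g\ge\big(N-b(R)\big)g(o)-CD^2\ge D^2 .
\]
Lemma~\ref{green} gives $\max g\le C\kappa(z)$. With Lemma~\ref{ball}(b) and \eqref{kappa}, we get $\sum_\D g^2\le C\kappa(z)D^2$.

Take $T=\{z\}$, so that $f=g/g(z)$. Use Lemma~\ref{count} with $s=-\tau g(z)$ and $\tau=c/\kappa(z)$, where $c$ is small. If $z\notin A$, then $W=0$. Since $A'\subset\D$ and $\log(1+x)\ge x-x^2$ for $x\ge-1/2$,
\[
\PP[z\notin A]\le\exp\Big(-\tau Ng(o)+\tau\sum_\D g+\tau^2\sum_\D g^2\Big)\le e^{-\tau D^2/2}\le e^{-cV}.
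\]
This is negligible. A union bound and Borel--Cantelli finish the proof.
\end{proof}

\subsection{The outer bound}

Let $U=\{y\in B_o(n):|y|>n-C_1D_y\}$ be the set of vertices left out by Lemma~\ref{inner}. The traps in $U$ can be deep, but they carry little weight.

\begin{lemma}\label{holes}
Almost surely for large $n$, every $g$ as in Lemma~\ref{ball} with $R=n$ satisfies $\sum_Ug\le CDH$.
\end{lemma}

\begin{proof}
If $d=2$, then $D_y\le CH$ for all $y$, and Lemma~\ref{ball}(a) suffices. Let $d\ge3$ and $k=C_2\ell^{1/(d-1)}$, with $C_2$ large. Call $y\in\Z^d$ \emph{trapped} if it is connected to the boundary of $\Lambda_y(k)$ and at most $V$ vertices lie within graph distance $k$ of it. If $y\in\C$ is not trapped, then $V\kappa(y)\le C\ell^{(d+1)/(d-1)}\le CH^2$, so $D_y\le CH$.

Suppose that $\rho(y)\le k$, that $y$ is sound at scale $k'=k/C$, and that (D) holds in $\Lambda_y(k')$. If $y$ were trapped, it would belong to $\C$. Lemma~\ref{growth} with $v=1$ would then give more than $\eps_0k'^d>V$ vertices within graph distance $k$, which is impossible. So $y$ is trapped with probability at most $Ce^{-ck}$.

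Being trapped depends only on the edges in $\Lambda_y(k)$. Split a box of radius $H$ into $Ck^d$ classes of vertices for which these events are independent. A class contains $\ell$ or more trapped vertices with probability at most $(CH^de^{-ck})^\ell$, which is negligible. Hence almost surely, for large $n$, every box of radius $H$ in $\Lambda(n^2)$ contains at most $Ck^d\ell\le Ch^2$ trapped vertices.

The part of $U$ where $\delta\le CH$ contributes at most $CDH$. The other vertices of $U$ are trapped and have $\delta\le Ch$. By Lemma~\ref{locmax} at radius $H$, they contribute at most $CH^{-d}h^2\sum_{0<\delta\le Ch}g\le CH^{-d}h^3D$. This is at most $CDH$, because $3(2d-1)/(2d-2)\le d+1$.
\end{proof}

The next lemma excludes thin tentacles. It is a local version of the iteration in \cite[Section 3]{DLYY}.

\begin{lemma}\label{tentacle}
There is $\eps_1>0$ such that, for $z\in\C$ and $C\ell\le r\le|z|$, the probability that $z\in A$ and at most $\eps_1r^d$ particles visit $B_z(r)$ is negligible.
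\end{lemma}

\begin{proof}
Put $k_i=\eps_1r^d(3/4)^i$ and $w_i=\max(\sqrt r,(k_i/\eps_0)^{1/d})$. Let $I\le C\log r$ be the first index with $k_I\le C_3\ell$, where $C_3$ is large. Set $s_0=r$. For $i<I$, let $j_i$ be the largest clear integer not exceeding $s_i-w_i$, and put $s_{i+1}=j_i-w_i-2$. By Lemma~\ref{clear},
\[
r-s_I\le C\eps_1^{1/d}r+C\sqrt r\log r+C\ell\le r/2
\]
if $\eps_1$ and $\ell/r$ are small.

Consider one of the first $k_i$ particles that visit $B_z(s_i)$. While it walks, at most $k_i$ vertices of this ball are occupied. To reach $B_z(s_{i+1})$, it must first enter $B_z(j_i)$ at some vertex $x$, and then leave $B_x(w_i)\subset B_z(s_i)$ without meeting a vacant vertex of $B_x(w_i)$. As a function of the starting point, the probability of the second step is subharmonic on $B_x(w_i)$ and vanishes at the vacant vertices. By Lemma~\ref{growth}, it is at most $1/2$ at $x$.

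So, with probability at least $1-e^{-ck_i}$, at most $k_{i+1}$ of these particles visit $B_z(s_{i+1})$. By induction, outside an event of negligible probability, if at most $k_0$ particles visit $B_z(r)$ then at most $C_3\ell$ visit $B_z(r/2)$. But $A$ is connected and contains $o$. If it contains $z$, it has at least $r/2-1>C_3\ell$ vertices in $B_z(r/2)$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{main}]
It remains to show that $\Eout\le CH$. Following \cite{AG2}, we look at the farthest point of the aggregate. Suppose that $n+\frac32D$ is the least integer with $A\subset B_o(n+\frac32D)$, and that $D\ge C_4H$ for a large constant $C_4$. By (S), we may assume $D\le n/100$. Some $z\in A$ satisfies $n+\frac32D-1\le|z|<n+\frac32D$.

Fix such a pair $(D,z)$, and take $\D=B_o(n+2D)$ and $T=B_z(D/4)$ in Lemma~\ref{count}. By Lemmas~\ref{inner} and~\ref{tentacle} and a union bound, it suffices to show that the event
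\[
\mathcal O=\big\{B_o(n)\setminus U\subset A\subset\D,\ \ W\ge\eps_1(D/4)^d\big\}
\]
has negligible probability.

We have $f=\sum_{x\in T}\nu(x)g_\D(\cdot,x)$, where $\nu=-Lf\ge0$ on $T$. The total mass of $\nu$ is $\cE(f)$. This is at most $CD^{d-2}$, by comparison with a linear cutoff supported in $B_z(D/2)$. Lemmas~\ref{ball} and~\ref{holes}, with $R=n$, give
\[
Nf(o)-\sum_{B_o(n)\setminus U}f\le CD^{d-1}H,\qquad \sum_{B_o(n)}f^2\le CD^d\ell .
\]
Moreover $f\le1-c$ on $B_o(n)$. Indeed, a walk from there must come to distance about $D$ from $z$ before hitting $T$. By Lemma~\ref{tube}, it then has probability at least $c$ of going around $T$ and leaving $\D$.

On $\mathcal O$ we have $|A\setminus A'|=W$. For $0<s\le1$, the variable in Lemma~\ref{count} is therefore at least
\[
\Big(\frac{1+s}{1+(1-c)s}\Big)^W\prod_{B_o(n)\setminus U}(1+sf).
\]
Consequently,
\[
\PP[\mathcal O]\le\exp\big(-csD^d+CsD^{d-1}H+Cs^2D^d\ell\big).
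\]
Take $C_4$ large, and $s$ a small constant times $1/\ell$. Then $\PP[\mathcal O]\le\exp(-cD^d/\ell)\le\exp(-c\ell^2)$.
\end{proof}

\section{A lower bound on the fluctuations}\label{s:lower}

We first find a trap near the sphere, and then show that too few particles enter it.

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Let $k=\alpha\ell$ and $w=k^{1/(d-1)}$, where $\alpha$ is a small constant. Let $\theta=\bP[o\in\C]$. For $x\in\Z^d$, put $x'=x+ke_1$ and $Q=x'+\{0,\dots,w-1\}^d$. Say that there is a \emph{trap at $x$} if the following hold.
\begin{itemize}
\item The segment from $x$ to $x'$ is open, and so are all edges between inner boundary vertices of $Q$.
\item Apart from the segment and the edges inside $Q$, all edges that touch $Q$ or an interior vertex of the segment are closed.
\item At least $\theta w^d/2$ vertices of $Q$ are connected inside $Q$ to its inner boundary.
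\item The vertex $x$ is connected to the boundary of $\Lambda_x(\ell^2)$ within the half-space $\{y_1\le x_1\}$.
\end{itemize}
These four events are independent. The first two prescribe at most $Ck$ edges. The third has probability at least $\theta/2$, since the expected number of such vertices is at least $\theta w^d$. The fourth has probability at least $c$, since half-spaces percolate for $p>p_c$ \cite{GM}. Fix $\alpha$ so that a trap has probability at least $n^{-1/4}$.

Let $r=\eta h$, where $\eta$ is a small constant. The constants below do not depend on $\eta$. The shell $\{n-3r\le|x|\le n-2r\}$ contains $n^{1/2}$ vertices with disjoint boxes $\Lambda_x(\ell^2)$. Almost surely, for all large $n$, there is a trap at one of them, say $x$. Since $\rho(x)\le C\ell$, we have $x\in\C$. As $k+w=o(r)$, the cube $Q$ lies within distance $n-r$ of $o$. Define
\[
\mathcal F=\{B_o(n-r)\subset A\subset B_o(n+r)\}.
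\]
On $\mathcal F$, at least $\theta w^d/2\ge c\ell^{d/(d-1)}$ particles visit $x'$.

Let $\D=B_{x'}(10r)$. An \emph{excursion} begins when a particle enters $B_{x'}(r)$ while no excursion is in progress. It ends when that particle settles or leaves $\D$. Continue the walk of each excursion until it leaves $\D$, even if the particle has settled. Call the excursion \emph{outgoing} if this walk leaves $B_o(n+r)$ before leaving $\D$.

By Lemma~\ref{tube}, each excursion is outgoing with conditional probability at least $c$. On $\mathcal F$, every outgoing excursion ends with its particle settling in $\D$, so there are at most $|\D|\le Cr^d$ of them. Hence the probability that $\mathcal F$ occurs and there are more than $C'r^d$ excursions is at most $e^{-cr^d}$, for a large constant $C'$.

The segment has resistance $k$, so $g_\D(x',x')\ge k$. By Lemma~\ref{green}, an excursion that begins at $y$ reaches $x'$ with conditional probability at most
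\[
g_\D(y,x')/g_\D(x',x')\le Cr^{2-d}/k .
\]
Among the first $C'r^d$ excursions, the number that reach $x'$ is thus dominated by a binomial variable with mean at most $Cr^2/k\le C\eta^2\ell^{d/(d-1)}$. For small $\eta$, Chernoff's bound gives $\PP[\mathcal F]\le C\exp(-c\ell^{d/(d-1)})$. By Borel--Cantelli, $\max(\Ein,\Eout)\ge\eta h$ for all large $n$.
\end{proof}

\section{Proof of Theorem~\ref{weak}}\label{s:weak}

It suffices to show that, for fixed $x$ and $r$, the estimate fails with negligible probability. We take $x=o$. In this section, gradients are taken along all edges of $\Z^d$, open or closed. Call $r$ \emph{small} if $r\le\ell^{K_0}$ and \emph{large} otherwise. Set
\[
m=(\log\ell)^2\ \text{ for small }r,\qquad m=\ell^{2/s_0}\ \text{ for large }r,
\]
where we may assume $s_0\le1$. We take $K_0$ large enough that $m^2\ll r$.

We first make the problem local. Let $\cL$ be the set of vertices whose open cluster has diameter at least $m$, and call the other clusters \emph{tiny}. For a tiny cluster $K$, let $\pi(K)$ be a nearest vertex of $\cL$, provided there is one within distance $m$. Here distances are in $|\cdot|_\infty$, and ties are broken by a fixed order. A function $u:\Z^d\to\R$ is \emph{admissible} in a box if $Lu=0$ there and, on each tiny cluster $K$ that meets the box, $u$ equals $u(\pi(K))$, or $0$ if $\pi(K)$ is undefined. Let $N_e$ be the number of vertices in the tiny clusters that touch the edge $e$. For $e\ni y$, we have $N_e\le C\min(m,\rho(y))^d$.

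Let $\mathcal U$ be the set of functions $u$ with $|u|\le1$ that are admissible in $\Lambda(3r)$. Put
\[
F=\sup_{u\in\mathcal U}\ \sup_\varphi\ \Big|\sum_\cL u\,\Delta\varphi\Big| ,
\]
with $\varphi$ as in the theorem. This variable depends only on the edges in $\Lambda(4r)$. Given $f$ as in the theorem with $|f|\le1$, extend it by $0$ to the rest of $\cL$, and then to the tiny clusters by the rule above. This produces $u\in\mathcal U$ with $\sum_\cL u\Delta\varphi=\sum_\C f\Delta\varphi$. So we must show that $\bP[F>\beta(r)r^{d-1}]$ is negligible.

The first lemma contains all that we need to know about an exceptional environment.

\begin{lemma}\label{reg}
Except with negligible probability, every $u\in\mathcal U$ satisfies
\begin{align}
\sum_{e\subset\Lambda(2r)}|\nabla u(e)|^2&\le m^C\big(r^{d-2}+\ell\big)&&\text{if $r$ is small},\label{small}\\
\sum_{e\subset\Lambda(2r)}\big(r^4|\nabla u(e)|^4+N_e^2\big)&\le Cr^d&&\text{if $r$ is large}.\label{large}
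\end{align}
\end{lemma}

\begin{proof}
Let $r$ be small. If $y$ is $m$-good and $e\ni y$, the values of $u$ at the ends of $e$ are values at two vertices of $\cL\cap\Lambda_y(3m)$. These are joined by an open path in $\Lambda_y(10m)$. By Cauchy--Schwarz and \eqref{cacc}, such edges contribute at most $Cm^{2d}r^{d-2}$ in total. Each of the other edges contributes at most $4$. Split $\Lambda(2r)$ into $Cm^d$ classes within which goodness is independent. A class contains $\ell$ or more vertices that are not $m$-good with probability at most $(Cr^de^{-cm})^\ell$, which is negligible. This proves \eqref{small}.

Let $r$ be large, and put $k=m^2$. Define
\[
Y(y)=k\,\sup\Big\{|\nabla u(e)|:\ e\ni y,\ u\text{ admissible in }\Lambda_y(k),\ \sum_{\cL\cap\Lambda_y(k)}u^2\le k^d\Big\}.
\]
This depends only on the edges in $\Lambda_y(2k)$, and $Y(y)\le2k^{1+d/2}$. Let $t=\max(\rho(y),\X(y))$. If $t\le m$, the values of $u$ at the ends of $e$ are values at vertices of $\C\cap\Lambda_y(3t)$, and (R) gives $Y(y)\le Ct^{1+d/2}$. If $t>m$, then $Y(y)\le2t^{2+d}$. So $Y(y)$ has bounded moments.

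The variables $Y(y)^4+\sum_{e\ni y}N_e^2$ thus have bounded means. Their size and their range of dependence are at most $\ell^C$, with $C$ independent of $K_0$. Apply Hoeffding's inequality in each class of independent variables. If $K_0$ is large, their sum over $\Lambda(2r)$ is at most $Cr^d$, except with negligible probability.

Outside another event of negligible probability, $\rho$ and $\X$ are at most $m$ throughout $\Lambda(4r)$. Then $\cL=\C$ in this box, and $\pi$ is defined for all tiny clusters that meet it. Let $u\in\mathcal U$ and $y\in\Lambda(2r)$. By (R), there is $a\in\R$ with $\sum_{\C\cap\Lambda_y(k)}(u-a)^2\le Ck^d(k/r)^2$. Since $u-a$ is admissible in $\Lambda_y(k)$, we get $|\nabla u(e)|\le CY(y)/r$ for $e\ni y$. This proves \eqref{large}.
\end{proof}

The next lemma says that an event of polynomially small probability can be turned into a typical configuration by flipping few edges. It is a form of Marton's coupling \cite{Mar}.

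\begin{lemma}\label{marton}
Let $\mathcal A$ be an event that depends on finitely many edges, with $\bP[\mathcal A]\ge n^{-10d}$. There is a coupling of $\omega\sim\bP[\,\cdot\mid\mathcal A]$ and $\omega'\sim\bP$ with the following property. If $P_e\ge0$ is a function of $\omega$, and $Q_e\ge0$ is a function of $\omega'$ that does not depend on $\omega'_e$, then
\[
\bE\sum_e\one_{\omega_e\ne\omega'_e}P_eQ_e\le C\sqrt\ell\,\Big(\bE\sum_eP_e^2Q_e^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Order the edges on which $\mathcal A$ depends. Let $p_e$ be the conditional probability that $\omega_e=1$, given $\mathcal A$ and the earlier edges. Given $\omega$, obtain $\omega'$ by flipping these edges independently, with probabilities $q_e$ equal to $(p_e-p)_+/p_e$ if $\omega_e=1$, and to $(p-p_e)_+/(1-p_e)$ if $\omega_e=0$. Given the earlier edges of both configurations, $\omega'_e$ is Bernoulli with parameter $p$. So $\omega'\sim\bP$.

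We have $q_e\le C|p_e-p|$. Pinsker's inequality and the chain rule for relative entropy give $\bE\sum q_e^2\le C\log(1/\bP[\mathcal A])\le C\ell$. By conditional independence, the left side in the lemma equals $\bE\sum q_eP_eQ_e$. Now apply Cauchy--Schwarz.
\end{proof}

Replacing a nonnegative function of $\omega'$ by its maximum over the two values of $\omega'_e$ changes its moments by at most a constant factor. The condition on $Q_e$ will therefore cost nothing.

We now collect the estimates for a typical environment. Extend $\phi$ to $\Z^d$ by giving it, on each finite cluster, its value at a nearest vertex of $\C$. Then $L\phi_i=0$ on all of $\Z^d$, and $J_{ij}(y)=\omega_{y,y+e_j}D_j\phi_i(y)$, where $D_jv(y)=v(y+e_j)-v(y)$. Normalize $\phi(o)=0$ and put $\chi(y)=\phi(y)-y$. The distance from $y$ to the vertex of $\C$ assigned to it has an exponential tail. Summing over the possible positions of this vertex and using (CF) and Cauchy--Schwarz, we get
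\begin{equation}\label{moments}
\bE|\nabla\phi(e)|^q\le C_q\quad\text{for all edges }e,\qquad \bE|\chi(y)|^2\le C\lambda(r)^2\quad\text{for }y\in\Lambda(2r).
\end{equation}

Let $\vartheta=\bP[o\in\cL]$. The field $Z=\one_\cL-\vartheta$ also satisfies \eqref{clt}, uniformly in $m$. Indeed, unless $\rho(y)>k$, the variable $\one_\cL(y)$ equals the indicator that the cluster of $y$ has diameter at least $\min(m,k)$. Its covariances therefore decay exponentially. Define
\[
\|\psi\|_*^2=\sum_{e\subset\Lambda(2r)}|\nabla\psi(e)|^2+r^{-2}\sum_{\Lambda(2r)}\psi^2 .
\]

\begin{lemma}\label{dual}
Let $Z$ be a stationary field with $\bE Z^2\le C$ that satisfies \eqref{clt}. There is a random variable $\mathcal Z$ with $\bE\mathcal Z^2\le Cr^d\lambda(r)^2$ such that $|\sum\psi Z|\le\mathcal Z\|\psi\|_*$ for all $\psi$ supported in $\Lambda(2r-1)$.
\end{lemma}

\begin{proof}
Let $\Delta_0$ be the Laplacian of the full lattice, and let $\Psi=(r^{-2}-\Delta_0)^{-1}Z$, a stationary field. By summation by parts, we may take $\mathcal Z=\|\Psi\|_*$. By \eqref{clt}, the spectral measure $\nu$ of $Z$ on $[-\pi,\pi]^d$ gives mass at most $Cs^{-d}$ to $\{|\zeta|\le1/s\}$. Summing over dyadic $s$,
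\[
\bE\mathcal Z^2\le Cr^d\int\frac{\nu(d\zeta)}{r^{-2}+|\zeta|^2}\le Cr^d\sum_{s\le r}s^{2-d}\le Cr^d\lambda(r)^2 .\qedhere
\]
\end{proof}

The proof of the theorem is a two-scale expansion in which the harmonic function comes from $\omega$ and the corrector comes from $\omega'$.

\begin{proof}[Proof of Theorem~\ref{weak}]
Let $\mathcal A$ be the event that $F>\beta(r)r^{d-1}$ and the conclusion of Lemma~\ref{reg} holds. It depends only on the edges in $\Lambda(4r)$. Suppose that $\bP[\mathcal A]\ge n^{-10d}$; we derive a contradiction. Take $(\omega,\omega')$ from Lemma~\ref{marton}, and mark with a prime the objects defined from $\omega'$. As a function of the edges of $\omega$ in $\Lambda(4r)$, choose $u\in\mathcal U$ and $\varphi$ with $|\sum_\cL u\Delta\varphi|>\beta(r)r^{d-1}$. Put
\[
G^2=r^{d-2}+\sum_{e\subset\Lambda(2r)}|\nabla u(e)|^2,\qquad \Phi=\{e\subset\Lambda(2r):\omega_e\ne\omega'_e\}.
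\]
Below, $\mathcal Z$ denotes functions of $\omega'$ with $\bE\mathcal Z^2\le Cr^d\lambda(r)^2$.

The function $w=\varphi+\sum_i\chi'_i\,\partial_i\varphi$ is supported in $\Lambda(r)$, where $u$ is harmonic for $\omega$. So $\sum_e\omega_e\nabla u(e)\nabla w(e)=0$. Since $|\nabla^2\varphi|\le1$,
\[
D_jw(y)=\sum_i\partial_i\varphi(y)\,D_j\phi_i'(y)+O\big(1+|\chi'(y+e_j)|\big).
\]
We replace $\omega$ by $\omega'$ in the main term, and bound the remainder by Cauchy--Schwarz and \eqref{moments}. This gives
\begin{equation}\label{twoscale}
\Big|\sum_{y,i,j}D_ju(y)\,\partial_i\varphi(y)\,J'_{ij}(y)\Big|\le G\mathcal Z+Cr\sum_{e\in\Phi}|\nabla u(e)|\,|\nabla\phi'(e)| .
\end{equation}
Since $\phi'_i$ is harmonic for $\omega'$, we have $\sum_{y,j}D_j(u\,\partial_i\varphi)(y)J'_{ij}(y)=0$. By the product rule, the left side of \eqref{twoscale} equals
\[
\Big|\sum_{y,i,j}\psi_{ij}(y)J'_{ij}(y)\Big|,\qquad\text{where }\psi_{ij}(y)=u(y+e_j)\,D_j\partial_i\varphi(y).
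\]
We have $\|\psi_{ij}\|_*\le CG$. By Lemma~\ref{dual}, replacing $J'_{ij}$ by $\bar a\one_{i=j}$ costs at most $G\mathcal Z$. Since $|\nabla^3\varphi|\le1/r$, the resulting sum is $\bar a\sum_{\Z^d}u\Delta\varphi+O(r^{d-1})$, and this last error is also of the form $G\mathcal Z$. So the right side of \eqref{twoscale} bounds $c|\sum_{\Z^d}u\Delta\varphi|$.

To return to $\cL$, write $\one_\cL=\vartheta+(\one_{\cL'}-\vartheta)+(\one_\cL-\one_{\cL'})$. Lemma~\ref{dual} with $\psi=u\Delta\varphi$ handles the second term. A vertex of $\Lambda(r)$ at which the third term is nonzero lies in a tiny cluster, of $\omega$ or of $\omega'$, that touches an edge of $\Phi$. Altogether,
\begin{equation}\label{final}
\beta(r)r^{d-1}<G\mathcal Z+Cr\sum_{e\in\Phi}|\nabla u(e)|\,|\nabla\phi'(e)|+C\sum_{e\in\Phi}(N_e+N'_e).
\end{equation}
We take expectations, using Lemma~\ref{marton} for the two sums. Put $\tau=\sqrt\ell\,r^{1-d/2}$. Then $\tau=\sqrt\ell$ if $d=2$, and $\tau\le1$ if $d\ge3$.

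Let $r$ be large. By \eqref{large}, $G\le Cr^{d/2-1}$. By \eqref{large}, \eqref{moments} and Cauchy--Schwarz, both sums in \eqref{final}, with their prefactors, have expectation at most $C\sqrt\ell\,r^{d/2}$. Hence
\[
\beta(r)\le C\big(\lambda(r)+\tau\big)\le CH/\ell .
\]
This is a contradiction if the constant in the definition of $\beta$ is large.

Let $r$ be small. Then $m^C$ and $\lambda(r)$ are $\ell^{o(1)}$. By \eqref{small}, $G\le\ell^{o(1)}r^{d/2-1}(1+\tau)$. Also $N_e,N'_e\le Cm^d$. By \eqref{moments} with $q$ arbitrarily large, $\bE\max_{e\subset\Lambda(2r)}|\nabla\phi'(e)|^2\le\ell^{o(1)}$, and the same holds after maximizing each term over $\omega'_e$. Now \eqref{final} gives
\[
H\ell^{-1/4}=\beta(r)\le\ell^{o(1)}(1+\tau)^2 .
\]
The left side is $\ell^{5/4}$ if $d=2$ and $K_1\ell^{3/4}$ if $d\ge3$. The right side is $\ell^{1+o(1)}$ and $\ell^{o(1)}$ respectively. This is again a contradiction.

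So $\bP[\mathcal A]<n^{-10d}$. Lemma~\ref{reg}, a union bound over $x$ and $r$, and Borel--Cantelli complete the proof.
\end{proof}

\end{document}
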